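\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\def\RR{\mathbb{R}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\E{\mathsf{E}}
\def\Vol{\mathrm{Vol}}
\def\Var{\mathrm{Var}}
\def\tr{\mathrm{tr}}
\def\bP{\bar P}
\def\bQ{\bar Q}
\def\eps{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Volume Fluctuations of Gaussian Convex Hulls and of Random Projections of Arbitrary Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K\subset\RR^N$ be a convex body and let $F$ be a uniformly random $n$-dimensional subspace. We show that there is an ellipsoid whose projection onto $F$ has, with high probability, the same volume as that of $K$, up to a factor independent of $n$ and $N$. If $K$ is in a suitable linear position, the ellipsoid is a ball and the factor is $1+O(n^{-c})$. Next, we find the best constant in the comparison of the first two moments of this volume, and prove a central limit theorem for its logarithm which holds for arbitrary sequences of convex bodies. Finally, we deduce the limit law of the volume of the convex hull of any high-dimensional Gaussian process with independent, identically distributed coordinates, and a necessary and sufficient condition for this volume to concentrate.
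\end{abstract}

\section{Introduction}

Many random convex sets are Gaussian images of deterministic ones. Examples are Gaussian polytopes and the convex hulls of Gaussian random walks and of Brownian motion. By a formula of Tsirelson \cite{T}, the expected volume of such a set is a multiple of an intrinsic volume. Eldan \cite{E} computed this expectation for Brownian motion in $\RR^n$, and asked whether the volume concentrates around it as $n\to\infty$. Much has since been learned about expectations and absorption probabilities for these hulls (see \cite{KZ,BZ,Ka}). In this paper we study the fluctuations of the volume, for all Gaussian processes at once. This amounts to studying the volume of a random projection of an arbitrary convex body.

Limit theorems for such volumes are known for particular bodies. Gaussian determinants are classical \cite{G}. With the dimension of the image fixed, central limit theorems were proved by B\'ar\'any and Vu \cite{BV} for Gaussian polytopes, by Paouris, Pivovarov and Zinn \cite{PPZ} for projections of the cube, and by Prochno, Th\"ale and Tuchel \cite{PTT} for $\ell_p$-balls. The results we know of for general bodies, such as \cite{PPV}, concern the $n$-th root of the volume. Likewise, Milman's $M$-ellipsoid \cite{M} reproduces the volumes of all projections of a body, but only up to a factor $C^N$. We will see that for typical projections there is no exponential loss.

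We now fix the setting. Let $1\le n<N$ and $d=N-n$. By a \emph{body} we mean a compact convex set $K\subset\RR^N$ of dimension at least $n$. Let $F$ be a uniformly random $n$-dimensional subspace, let $K|F$ be the orthogonal projection of $K$ onto $F$, and define
$$
Y_K=\frac{\Vol_n(K|F)}{\EE\,\Vol_n(K|F)}.
$$
By Kubota's formula, the denominator is proportional to the intrinsic volume $V_n(K)$. Let $u$ be a random unit vector whose law is proportional to the area measure $S_n(K,\cdot)$, and write $\E$ for the average over $u$. Set
$$
\bQ=d\,\E[u\otimes u],\qquad \bP=I-\bQ,\qquad m=\tr(\bP\bQ),\qquad \mu=\frac{dm}{d-m}.
$$
We will see that $\bP$ is the gradient of $\log V_n$ under linear deformations of $K$, and that $0\le\bP\le I$. Since $\tr\,\bP=n$, we have $m=n-\tr\,\bP^2\in[0,nd/N]$ and $\mu\in[0,n]$. The value $\mu=0$ occurs for $n$-dimensional bodies, and $\mu=n$ for the ball.

Our first theorem says that the volumes of most projections of a body are those of an ellipsoid.

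\begin{theorem}\label{thmell}
For every $n$ and every body $K\subset\RR^N$ there is an ellipsoid $\mathcal E$ such that $\Lambda=\Vol_n(K|F)/\Vol_n(\mathcal E|F)$ satisfies
\begin{equation}\label{tight}
\PP(\lambda^{-1}\le\Lambda\le\lambda)\ge1-C\lambda^{-c},\qquad\forall\lambda\ge1,
\end{equation}
and
\begin{equation}\label{close}
\PP\big(|\Lambda-1|\le C(1+\mu)^{-c}\big)\ge1-C(1+\mu)^{-c}.
\end{equation}
Here $C,c>0$ are universal constants.
\end{theorem}

One cannot replace $\mu$ by $n$ in (\ref{close}). Indeed, for $K=[0,1]^2\times[0,L]^{N-2}$ with $L$ large, the volume of $K|x^\perp$ is nearly proportional to $|x_1|+|x_2|$. After a linear change of coordinates, however, every body has almost constant $n$-dimensional brightness.

\begin{theorem}\label{thmconst}
Every convex body in $\RR^N$ with non-empty interior has an invertible linear image $K$ for which $\bP=\frac nNI$. For every such $K$,
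$$
\Var\big[\Vol_n(K|F)\big]\le Cn^{-c}\,\big(\EE\,\Vol_n(K|F)\big)^2 .
$$
\end{theorem}

The position is the one minimizing $V_n$, studied by Giannopoulos and Milman \cite{GM}. Bodies with an irreducible symmetry group, such as the $\ell_p$-balls and the regular simplex, are already in it.

Our next result bounds the fluctuations in an arbitrary position. Let
$$
b_k=\frac{\sqrt\pi\,\Gamma(k/2+1)}{\Gamma((k+1)/2)}\sim\sqrt{\pi k/2}.
$$

\begin{theorem}\label{thmmom}
For every body $K$ one has $\EE Y_K^2\le b_nb_d/b_N$, with equality if $\dim K=n$. Moreover, for $p\ge1$ and for $-1<p\le0$,
$$
\EE Y_K^p\le C_p\,(nd/N)^{p(p-1)/4}.
$$
\end{theorem}

In high dimensions, the law of $Y_K$ depends on $K$ only through
$$
\sigma^2=\frac12\log\frac{1+nd/N}{1+m}.
$$

\begin{theorem}\label{thmclt}
Consider any sequence of bodies with $\min(n,d)\to\infty$.

(i) If $\sigma\to\sigma_0<\infty$, then $\log Y_K$ converges in law to $\mathcal N(-\sigma_0^2/2,\sigma_0^2)$, and $\Var\,Y_K\to e^{\sigma_0^2}-1$.

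(ii) If $\sigma\to\infty$, then $(\log Y_K+\sigma^2/2)/\sigma$ converges in law to $\mathcal N(0,1)$.
\end{theorem}

We return to convex hulls. For each $n$, take a centered, almost surely bounded Gaussian process on a countable set. The process may depend on $n$, and continuous processes on compact metric spaces are covered by passing to a dense subset. Use $n$ independent copies as the coordinates of a process in $\RR^n$. Let $H_n$ be the volume of the convex hull of its range, divided by its expectation, which we assume to be positive. Let $q_n$ be twice the variance of the component of $H_n$ in the second Wiener chaos. If the process is $z\mapsto\ip{g,z}$, with $g$ a standard Gaussian vector and $z$ ranging over a body $K$, then $q_n=\tr\,\bP^2/n$.

\begin{corollary}\label{corhull}
One has $\EE H_n^2\le b_n$, with equality for the Gaussian simplex, and $0\le q_n\le1$. As $n\to\infty$, both parts of Theorem \ref{thmclt} hold for $H_n$ with
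$$
\sigma^2=\frac12\log\frac{1+n}{1+n(1-q_n)}.
$$
In particular, $\Var\,H_n\to(1-q)^{-1/2}-1$ if $q_n\to q<1$. The volume concentrates, in probability or in $L^2$, if and only if $q_n\to0$.
\end{corollary}

For $n=1$, the first inequality is the sharp comparison $\EE\|g\|^2\le\frac\pi2(\EE\|g\|)^2$ for Gaussian norms, which Lata{\l}a and Oleszkiewicz \cite{LO} derived from their $S$-inequality. As an example of the limit law, take the convex hull of $k>n$ independent standard Gaussian points in $\RR^n$. Then $K$ is a regular simplex, and symmetry gives $q_n=n/(k-1)$. So the volume of a high-dimensional Gaussian polytope concentrates exactly when $k/n\to\infty$. If $n/k\to\alpha<1$, it is asymptotically log-normal with $\sigma_0^2=-\frac12\log(1-\alpha)$.

Our method is to project $K$ one dimension at a time, so that $V_n$, suitably normalized, is a martingale. The main point is that $\mu$ is almost conserved along the way, for every body. Following a martingale through the Hilbert--Schmidt norm of a covariance matrix is an idea familiar from stochastic localization \cite{E2,LV}. We also use two classical tools: the vanishing divergence of Newton tensors \cite{R}, and Hilbert's reading of the Alexandrov--Fenchel inequality as a spectral gap (see \cite{SvH}).

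Section 2 contains estimates for the vector $u$. In Section 3 we derive formulas for a single projection, and in Section 4 we use them to find how $m$ changes. Theorem \ref{thmmom} is proven in Section 5, Theorems \ref{thmell} and \ref{thmconst} in Section 6, and Theorem \ref{thmclt} and its corollary in Section 7. Section 8 raises some questions.

The letters $C,c$ stand for positive universal constants, which may differ from line to line. For vectors, matrices and tensors, $\ip{\cdot,\cdot}$ and $|\cdot|$ are the Euclidean (Hilbert--Schmidt) product and norm, and $v\otimes w=vw^T$. We write $\EE$, $\PP$ and $\|\cdot\|_p$ with respect to the random projections, and $\mathbb B$ for the unit ball. The facts we use about mixed volumes are in \cite[Chapters 4, 5 and 7]{S}.

\section{The random normal vector}

In this section we show that $u$ behaves at least as well as a uniform point on a sphere in $\RR^d$.

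Call $K$ \emph{smooth} if its support function $h$ is $C^\infty$ away from the origin and the eigenvalues $r_1(u),\dots,r_{N-1}(u)$ of $\nabla^2h(u)$ on $u^\perp$ are positive. Smooth bodies are dense, and their projections are smooth. Both $\bQ$ and the function $F\mapsto\Vol_n(K|F)$ depend continuously on $K$. We therefore assume that bodies are smooth unless stated otherwise.

Choose orthonormal eigenvectors of $\nabla^2h(u)$ measurably. Pick a unit vector $u$ and an $n$-element set $J\subset\{1,\dots,N-1\}$ with joint density proportional to $r_J(u)=\prod_{i\in J}r_i(u)$. Then $u$ has the law specified above, and from now on $\E$ also averages over $J$. Let $P$ be the orthogonal projection onto the span of the eigenvectors indexed by $J$, and let $Q=I-P$. Thus
$$
Pu=0,\qquad Qu=u,\qquad\tr\,Q=d.
$$
Let $U=\chi_du$, where $\chi_d$ is an independent $\chi$-variable with $d$ degrees of freedom.

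\begin{lemma}\label{lemibp}
Let $A$ be a symmetric matrix, let $a=\ip{A,Q}$, and let $T$ be either $Q$ or $aQ-QAQ$. If $\xi:\RR^N\to\RR^N$ is locally Lipschitz and positively homogeneous of degree $k\ge1$, then
$$
\E\ip{TU,\xi(U)}=\E\,\tr\big(T\,D\xi(U)\big).
$$
In particular,
\begin{equation}\label{stein}
(d+k-1)\,\E\ip{u,\xi(u)}=\E\,\tr\big(Q\,D\xi(u)\big).
\end{equation}
\end{lemma}

\begin{proof}
The cofactor matrix of a Hessian is divergence free. We apply this to $\lambda\nabla^2h+I+\delta A$ on $\RR^N\setminus\{0\}$. The coefficient of $\lambda^n$ in $\det(\lambda\nabla^2h+X)$ is $\sum_Jr_J\det(X|_Q)$, where $X|_Q$ is the compression of $X$ to the range of $Q$. Its gradient at $X=I+\delta A$ is
$$
\sum_Jr_J\big(Q+\delta(aQ-QAQ)\big)+O(\delta^2).
$$
Hence the smooth field $\sum_Jr_JT$ is divergence free for both choices of $T$.

Since $r_J$ is homogeneous of degree $-n$, the pair $(U,J)$ has density proportional to $r_J(y)e^{-|y|^2/2}$. Integration by parts gives the first formula, as the boundary term on a small sphere of radius $r$ is $O(r^{d-1+k})$. The second follows from $\E\chi_d^{k+1}=(d+k-1)\E\chi_d^{k-1}$.
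\end{proof}

Taking $\xi$ linear in (\ref{stein}) shows that $\bQ=\E Q$. Therefore $\bP=\E P$ and $0\le\bP\le I$. For a unit vector $e$, the choice $\xi(y)=\ip{y,e}^{2k-1}e$ gives
\begin{equation}\label{moments}
(d+2k-2)\,\E\ip{u,e}^{2k}=(2k-1)\,\E\big[\ip{u,e}^{2k-2}|Qe|^2\big].
\end{equation}
Since $|Qe|\le1$, all even moments of $\ip{u,e}$ are at most those of a coordinate of a uniform point on $S^{d-1}$. In particular,
\begin{equation}\label{subg}
\E\ip{u,e}^2\le\frac1d,\qquad\E\ip{u,e}^4\le\frac3{d^2},\qquad\E\,\mathbf 1_{\{|\ip{u,e}|>r\}}\le2e^{-dr^2/2}.
\end{equation}

Now let $d\ge2$. For differences of support functions $g,f$, with $f$ smooth, the expression of mixed volumes by mixed discriminants reads
$$
V(g,f):=\frac{V(K[n],g,f,\mathbb B[d-2])}{V(K[n],\mathbb B[d])}=\frac{\E\big[g(u)\,\tr(Q\nabla^2f(u))\big]}{d-1}.
$$
For $f_A(y)=\ip{Ay,y}/|y|$, differentiation gives
\begin{equation}\label{mixed}
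V(g,f_A)=\E\big[g(u)\ip{S,A}\big],\qquad S:=\frac{2Q-(d+1)\,u\otimes u}{d-1}.
\end{equation}

\begin{lemma}\label{lemvar}
For $d\ge2$ and every symmetric matrix $A$,
$$
\Var\ip{Au,u}\le\frac4{d^2}\,\tr(A^2\bQ),\qquad\Var\ip{A,Q}\le11\,\tr(A^2\bQ).
$$
\end{lemma}

\begin{proof}
Let $z=\ip{Au,u}$ and $a=\ip{A,Q}$. Formula (\ref{stein}) with $\xi(y)=\ip{Ay,y}Ay$ gives $(d+2)\E z^2=\E[az]+2\E|QAu|^2$. So by (\ref{mixed}),
$$
(d-1)V(f_A,f_A)=(d+3)\E z^2-4\E|QAu|^2 .
$$
The Alexandrov--Fenchel inequality gives $V(f_A,f_A)\le V(f_A,|\cdot|)^2=(\E z)^2$. It applies because it is unaffected by adding a large multiple of $|\cdot|$ to $f_A$. As $\E|Au|^2=\tr(A^2\bQ)/d$, the first bound follows.

Let $w=\ip{AU,U}$, so that $\E w=\E a$. Apply Lemma \ref{lemibp} with $T=aQ-QAQ$ and $\xi(y)=Ay$, and then with $T=Q$ and $\xi(y)=\ip{Ay,y}Ay$. We get
$$
\E a^2=\E[aw]-\E|QAU|^2+\E|QAQ|^2,\qquad\E[aw]=\E w^2-2\E|QAU|^2 .
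$$
Thus $\Var\,a\le\Var\,w+\tr(A^2\bQ)$. Finally,
$$
\Var\,w=d(d+2)\Var\,z+2d(\E z)^2\le10\,\tr(A^2\bQ).\qedhere
$$
\end{proof}

By duality, applied to each coordinate, (\ref{subg}) and Lemma \ref{lemvar} show that any random tensor $\eta$ satisfies
\begin{equation}\label{bessel}
|\E[\eta\otimes u]|^2\le\frac{\E|\eta|^2}d,\qquad
|\E[(\eta-\E\eta)\otimes u\otimes u]|^2\le\frac{4\,\E|\eta|^2}{d^2}.
\end{equation}

We close the section with the meaning of $\bP$. For any body $K$, smooth or not, $V_n(e^{tA}K)$ is proportional to $e^{t\,\tr A}\,V(K[n],e^{-tA}\mathbb B[d])$. On the sphere, the support function of $e^{-tA}\mathbb B$ equals $1-t\ip{Au,u}+O(t^2)$ in the $C^2$ norm. Hence
\begin{equation}\label{grad}
\partial_t\log V_n(e^{tA}K)\big|_{t=0}=\tr\,A-d\,\E\ip{Au,u}=\ip{A,\bP}.
\end{equation}

\section{A formula for a single projection}

Let $x$ be a standard Gaussian vector in $\RR^N$. We regard $K^x=K|x^\perp$ as a body in $x^\perp$, so that $n$ is unchanged and $d$ drops by one. Our aim here is to express its intrinsic volume and its matrix $\bQ^x$ in terms of $(u,Q)$. Define
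$$
\rho=\sqrt{\pi/2}\,|\ip{x,u}|,\qquad\eps=\sqrt{\pi/2}\;\mathrm{sgn}\ip{x,u},\qquad R(x)=\E\rho .
$$
Then $\EE R=1$, and $\nabla R=\E[\eps u]$ has norm at most $C/\sqrt d$ by (\ref{bessel}). If $\rho',\eps'$ correspond to a second unit vector $u'$ and $t=\ip{u,u'}$, then
$$
\EE[\eps\eps']=\arcsin t,\qquad\EE[\rho\rho']=\varphi(t):=\sqrt{1-t^2}+t\arcsin t .
$$
Since $\varphi''=(1-t^2)^{-1/2}$, the even function $\varphi$ has non-negative Taylor coefficients. Also, $\varphi(t)=1+t^2/2+O(t^4)$ and $\varphi(t)\le1+t^2$.

The projection formula for mixed volumes shows that $V_n(K^x)$ is proportional to $\E|\ip{x/|x|,u}|$. Therefore
\begin{equation}\label{theta}
R=\theta\cdot\frac{|x|}{\EE|x|},\qquad\text{where }\ \theta:=\frac{V_n(K^x)}{\EE V_n(K^x)},
\end{equation}
and the two factors are independent. Write
$$
s=s(K)=\frac{|\bQ|^2}{d^2}=\frac{d-m}{d^2},\qquad\gamma_k=\frac{k}{(\EE\chi_k)^2}=1+\frac1{2k}+O(k^{-2}),
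$$
and note that $\gamma_1\cdots\gamma_k=b_k$.

\begin{lemma}\label{lemtheta}
One has $\EE\theta^2\le\gamma_d/\gamma_N$, $\Var\,\theta\le s$ and
\begin{equation}\label{vartheta}
\Var\,\theta=\frac12\Big(\frac{d-m}{d^2}-\frac1N\Big)+O(d^{-2}).
\end{equation}
If $K'$ is a second body, then $\EE(\theta-\theta')^2\le C(1+|\bQ-\bQ'|^2)/d^2$. Moreover, $\|\theta-1\|_p\le C_p/\sqrt d$ for $p\ge1$, and
\begin{gather}
\EE\theta^p=1+\tfrac12p(p-1)\Var\,\theta+O_p(d^{-3/2}),\qquad\forall p>-1,\label{power}\\
\EE\big|\log\theta-(\theta-1)+\tfrac12(\theta-1)^2\big|\le Cd^{-3/2}.\label{log}
\end{gather}
\end{lemma}

\begin{proof}
Let $t$ be the scalar product of two independent copies of $u$. Then $\gamma_N\EE\theta^2=\EE R^2=\E\varphi(t)$ and $\E t^2=s$. By the moment comparison following (\ref{moments}), $\E\varphi(t)$ is at most its value for $u$ uniform on $S^{d-1}$. In that case $R$ has the law of $\chi_d/\EE\chi_d$, so the value is $\gamma_d$. The two statements on $\Var\,\theta$ follow from the bounds on $\varphi$ and from (\ref{subg}). In the same way,
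$$
\EE(\theta-\theta')^2\le\EE(R-R')^2=\frac{|\bQ-\bQ'|^2}{2d^2}+O(d^{-2}).
$$

By (\ref{theta}), Jensen's inequality and Gaussian concentration, $\|\theta-1\|_p\le\|R-1\|_p\le C_p/\sqrt d$. For $0<r<1$, Jensen's inequality also gives $\EE\theta^{-r}\le\EE R^{-r}\le\EE\rho^{-r}\le C_r$. The Taylor remainders in (\ref{power}) and (\ref{log}) are at most $C_p|\theta-1|^3(1+\theta^p)$ and $C|\theta-1|^3(1+\theta^{-1/4})$. H\"older's inequality completes the proof.
\end{proof}

\begin{lemma}\label{lemformula}
Let $d\ge2$, and extend $\bQ^x$ by zero on the line spanned by $x$. Then
$$
R\,\bQ^x=(d-1)\,\E[\rho S]=\E[\rho Q-\eps\,Qx\otimes u].
$$
\end{lemma}

\begin{proof}
Let $g$ be the support function of a segment parallel to $x$. By the projection formula, $V(g,f)/V(g,|\cdot|)$ is the integral of $f$ against the normalized $n$-th area measure of $K^x$ in $x^\perp$. Taking $f=f_A$ and using (\ref{mixed}) gives the first equality. Formula (\ref{stein}) with $\xi(y)=|\ip{x,y}|Ay$, for an arbitrary matrix $A$, gives
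$$
(d+1)\E[\rho\,u\otimes u]=\E[\rho Q+\eps\,Qx\otimes u],
$$
and the second equality follows.
\end{proof}

\section{The evolution of the overlap}

For two bodies $K,K'\subset\RR^N$, define their \emph{overlap} by
$$
m(K,K')=\ip{\bQ,\bP'}=d-\ip{\bQ,\bQ'}\in[0,d].
$$
It is symmetric in $K$ and $K'$, and $m(K,K)$ is the number $m$ of the introduction. The next lemma is the main ingredient in our proofs. It says that, to leading order, the drift of the overlap depends on the overlap alone.

\begin{lemma}\label{lemmain}
Let $d\ge2$, $m=m(K,K')$ and $M=1+m(K,K)+m(K',K')+m$. Then $\Delta=m(K^x,K'^x)-m$ satisfies
$$
\|\Delta\|_2\le\frac{CM}d,\qquad\Big|\EE\Delta+\frac{m^2}{d^2}\Big|\le\frac{CM}{d^{4/3}} .
$$
\end{lemma}

\begin{proof}
Primed objects refer to $K'$. We take $(u',Q')$ independent of $(u,Q)$, and let $\E$ average over both.

\medskip\noindent\textbf{Step 1.} We decompose $\Delta$. Since $\bQ^x$ is symmetric and annihilates $x$,
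$$
m(K^x,K'^x)=\ip{\bQ^x,\;I-\bQ'^x-x\otimes\nabla R'/R'} .
$$
By Lemma \ref{lemformula}, the second matrix equals $\E[\rho'P'-\eps'P'x\otimes u']/R'$. Put $Z=Q-\bQ$ and $Z'=P'-\bP'$, and define
$$
X=\E[\rho Z-\eps\,Qx\otimes u],\qquad X'=\E[\rho'Z'-\eps'P'x\otimes u'].
$$
Then
\begin{equation}\label{decomp}
\Delta=\frac{\ip{X,\bP'}}R+\frac{\ip{\bQ,X'}}{R'}+\frac{\ip{X,X'}}{RR'} .
\end{equation}

Let $\zeta=\ip{Z,\bP'}$ and $\zeta'=\ip{Z',\bQ}=\ip{Q'-\bQ',\bP}$. The matrices $Z,Z'$ have operator norm at most $1$. We have $\E|Z|^2=m(K,K)$ and $\E|Z'|^2=m(K',K')$. Together with Lemma \ref{lemvar}, this gives
\begin{equation}\label{basic1}
\E\big[|Z|^2+|Z'|^2+\zeta^2+\zeta'^2\big]\le CM,\qquad
\Var\ip{\bP'u,u}+\Var\ip{\bP u',u'}\le\frac{CM}{d^2}.
\end{equation}
Also, $\E|P'u|^2=\E\ip{\bP'u,u}=m/d$. More generally, $\E[u\otimes u]=\bQ/d$ and its primed analogue give
\begin{equation}\label{basic2}
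\E|v|^2\le M/d\quad\text{for }v=P'u,\ Pu',\ \bP'u,\ \bP u',\ \bP'u',\ Zu',\ Z'u .
\end{equation}

\medskip\noindent\textbf{Step 2.} We treat the linear terms. We have
$$
\ip{X,\bP'}=\E[\rho\zeta]-\E[\eps\ip{v,x}],\qquad\ip{\bQ,X'}=\E[\rho'\zeta']-\E[\eps'\ip{v',x}],
$$
where $v=Q\bP'u$ and $v'=P'\bQ u'=-P'\bP u'$. Here $\ip{v,u}=\ip{\bP'u,u}$ and $\ip{v',u'}=0$. Since $\EE[\eps x]=u$,
\begin{equation}\label{linmean}
\EE\ip{X,\bP'}=-m/d,\qquad\EE\ip{\bQ,X'}=0 .
\end{equation}

We claim that both terms have $L^2$ norm at most $CM/d$. We treat the first, using only that $\E\zeta=0$, $\E\zeta^2\le CM$, $\E|v|^2\le M/d$ and $\E\ip{v,u}^2\le CM^2/d^2$. These facts hold for the primed objects as well.

Let tildes denote an independent copy, and let $t=\ip{u,\tilde u}$. By (\ref{subg}) and (\ref{bessel}),
$$
\|\E[\rho\zeta]\|_2^2=\E[\zeta\tilde\zeta\varphi(t)]\le\tfrac12|\E[\zeta\,u\otimes u]|^2+C\,\E[\zeta^2t^4]\le CM/d^2 .
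$$
Let $\Pi$ be the projection onto the span of $u$ and $\tilde u$. The signs $\eps,\tilde\eps$ depend only on $\Pi x$, so
$$
\EE\big[\eps\tilde\eps\ip{v,x}\ip{\tilde v,x}\big]=\ip{v,\tilde v}\arcsin t+O(|\Pi v||\Pi\tilde v|).
$$
Considering the cases $|t|\le1/2$ and $|t|>1/2$ separately, we see that
$$
|\Pi v|^2\le C\big(\ip{v,u}^2+\ip{v,\tilde u}^2+t^2|v|^2\big).
$$
As $|\arcsin t-t|\le t^2$, we conclude that
$$
\|\E[\eps\ip{v,x}]\|_2^2\le|\E[v\otimes u]|^2+C\,\E\ip{v,u}^2+C\,\E|v|^2/d\le CM^2/d^2 .
$$

\medskip\noindent\textbf{Step 3.} We show that $\|\ip{X,X'}\|_2\le CM/d$. Write
$$
X=W-\bQ x\otimes\nabla R,\qquad X'=W'-\bP'x\otimes\nabla R',
$$
where $W=B-\E[\eps\,Zx\otimes u]$ and $B=\E[\rho Z]$, and $W',B'$ are defined in the same way. By (\ref{bessel}),
$$
|\nabla B|^2\le CM/d,\qquad|W-B|^2\le C\,\E|Zx|^2/d .
$$
Since $\EE B=0$, the Gaussian Poincar\'e and concentration inequalities give $\|B\|_4^2\le CM/d$. The non-negative quadratic form $\E|Zx|^2$ has trace at most $M$, so $\|W\|_4^2\le CM/d$ too. The same holds for $W'$, whence $\|\ip{W,W'}\|_2\le CM/d$.

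The quadratic form $\ip{\bQ x,\bP'x}$ has mean $m$ and variance at most $2|\bQ\bP'|^2\le2m$. So $\ip{\bQ x,\bP'x}\ip{\nabla R,\nabla R'}$ also has $L^2$ norm at most $CM/d$.

For the two cross terms, it suffices to bound the $L^2$ norms of $W^T\bP'x$ and $W'^T\bQ x$ by $C\sqrt{M/d}$. We have
$$
W^T\bP'x=B\bP'x-\E\big[\eps\ip{Zx,\bP'x}\,u\big].
$$
The second term obeys the required bound by (\ref{bessel}) and (\ref{basic1}), because $\EE\ip{Zx,\bP'x}^2\le\zeta^2+2|Z|^2$. For the first term, recall that Gaussian integration by parts gives, for a Lipschitz matrix field $\Phi$ with row-wise divergence $\mathrm{div}\,\Phi$,
$$
\EE|\Phi(x)x-\mathrm{div}\,\Phi|^2\le\EE|\Phi|^2+\EE|\nabla\Phi|^2 .
$$
Take $\Phi=B\bP'$. The right side is at most $CM/d$. Moreover, $\mathrm{div}\,\Phi=\E[\eps Z\bP'u]$ has squared norm at most $CM/d$, by (\ref{basic2}). The vector $W'^T\bQ x$ is handled identically, using $Z'\bQ u'=-\bP'u'-Z'\bP u'$.

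\medskip\noindent\textbf{Step 4.} We compute the mean of $\ip{X,X'}$. Now let $t=\ip{u,u'}$. Gaussian integration by parts gives
\begin{align*}
\EE[\rho\eps'x]&=(\arcsin t)\,u+\sqrt{1-t^2}\,u',\\
\EE[\eps\eps'\,x\otimes x]&=(\arcsin t)I+\frac{u\otimes u'+u'\otimes u-t(u\otimes u+u'\otimes u')}{\sqrt{1-t^2}} .
\end{align*}
Using $Qu=u$ and $P'u'=0$, we obtain $\EE\ip{X,X'}=\E\Theta$, where
\begin{align*}
\Theta={}&\varphi(t)\ip{Z,Z'}-\sqrt{1-t^2}\,\ip{Z'u,u}+t\arcsin t\,\ip{Q,P'}\\
&-\arcsin t\,\big(\ip{P'u,Zu'}+\ip{Qu',Z'u}\big)-\frac{t\big(\ip{Pu',P'u}+t|P'u|^2\big)}{\sqrt{1-t^2}} .
\end{align*}
We compare this with
$$
\Theta_0=(1+t^2/2)\ip{Z,Z'}-\ip{Z'u,u}+t^2\ip{Q,P'} .
$$
Both are bounded by $Cd$, since $|Z|^2,|Z'|^2\le2d$ and $|Pu'|,|P'u|\le\sqrt{1-t^2}$. So by (\ref{subg}), the event $|t|>d^{-1/3}$ contributes $O(d^{-2})$ to $\E|\Theta-\Theta_0|$. Note that
$$
\ip{Qu',Z'u}=-\ip{\bP'u',u}-\ip{Pu',Z'u}.
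$$
Hence, when $|t|\le d^{-1/3}$,
\begin{align*}
|\Theta-\Theta_0|\le{}&Cd^{-4/3}\big(|Z||Z'|+\ip{Q,P'}\big)+Cd^{-1/3}\big(|\ip{Z'u,u}|+|\ip{\bP'u',u}|\big)\\
&+Cd^{-1/3}\big(|P'u|^2+|Pu'|^2+|Zu'|^2+|Z'u|^2\big).
\end{align*}
We have $\E|\ip{Z'u,u}|\le2m/d$ and $\E\ip{\bP'u',u}^2\le M/d^2$. With (\ref{basic1}) and (\ref{basic2}), this shows that $\E|\Theta-\Theta_0|\le CMd^{-4/3}$.

To evaluate $\E\Theta_0$, write $\ip{Q,P'}=m+\zeta+\zeta'+\ip{Z,Z'}$. The variables $\ip{Z,Z'}$ and $\ip{Z'u,u}$ have mean zero, and $\E t^2=(d-m)/d^2$. By (\ref{bessel}) and (\ref{basic1}), each of
$$
\E[t^2\ip{Z,Z'}]=\ip{\E[Z\otimes u\otimes u],\E[Z'\otimes u'\otimes u']},\qquad
\E[t^2\zeta]=-\tfrac1d\,\E[\zeta\ip{\bP'u,u}]
$$
is $O(M/d^2)$, and so is $\E[t^2\zeta']$. Therefore
\begin{equation}\label{quadmean}
\EE\ip{X,X'}=\frac md-\frac{m^2}{d^2}+O(Md^{-4/3}).
\end{equation}

\medskip\noindent\textbf{Step 5.} By Gaussian concentration, $R,R'\in[1/2,2]$ outside an event of probability $Ce^{-cd}$. Since $|\Delta|\le d$, the bound on $\|\Delta\|_2$ follows from (\ref{decomp}) and Steps 2 and 3. As $\|R-1\|_2$ and $\|R'-1\|_2$ are $O(d^{-1/2})$, the Cauchy--Schwarz inequality shows that removing the denominators in (\ref{decomp}) changes the mean by $O(Md^{-3/2})$. It remains to add (\ref{linmean}) and (\ref{quadmean}).
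\end{proof}

When $s$ is much smaller than $1/d$, we will need the following complement.

\begin{lemma}\label{lemsmall}
For $d\ge2$ one has $\EE[\theta^2s(K^x)]\le s\,(1+Cs+Cd^{-2})$.
\end{lemma}

\begin{proof}
Let tildes denote an independent copy, and let $t=\ip{u,\tilde u}$. Since $\E S=\bQ/d$, formula (\ref{theta}) and Lemma \ref{lemformula} give
$$
\EE[\theta^2s(K^x)]\le\EE|\E[\rho S]|^2=\E\big[\varphi(t)\ip{S,\tilde S}\big]\le s+\E\big[t^2|\ip{S,\tilde S}|\big].
$$
Moreover,
$$
|\ip{S,\tilde S}|\le C\Big(\frac{\ip{Q,\tilde Q}}{d^2}+\frac{|\tilde Qu|^2}d+\frac{|Q\tilde u|^2}d+t^2\Big).
$$
It suffices to show that each of these four terms has second moment at most $C(s^2+s/d^2)$.

Let $k=|\bQ|^2=d^2s$. By Lemma \ref{lemvar}, $\E\ip{\bQ,\tilde Q}^2\le k^2+Ck$. The same lemma, applied conditionally with $A=\tilde Q$, then gives
$$
\E\ip{Q,\tilde Q}^2\le k^2+Ck,\qquad\E|\tilde Qu|^4\le(k^2+Ck)/d^2 .
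$$
Finally, (\ref{moments}) gives $(d+2)\E t^4=3\E[t^2|Q\tilde u|^2]$, so $\E t^4\le9\,\E|Q\tilde u|^4/d^2$.
\end{proof}

\section{Moments of the volume}

We now iterate. Let $K_d=K$, and obtain $K_{j-1}$ by projecting $K_j$ onto a uniformly random hyperplane of its ambient space, which has dimension $n+j$. Then $K_0=K|F$ with $F$ uniform. Time runs in the direction of decreasing $j$.

Let $m_j,s_j,\theta_j$ be the quantities associated with $K_j$, and let $v_j$ be the variance of $\theta_j$ given the past. The process
$$
Y_j=\frac{V_n(K_j)}{\EE V_n(K_j)}=\prod_{i=j+1}^d\theta_i
$$
is a martingale, with $Y_d=1$ and $Y_0=Y_K$.

\begin{proof}[Proof of Theorem \ref{thmmom}]
Lemma \ref{lemtheta} gives
$$
\EE Y_K^2\le\prod_{j=1}^d\frac{\gamma_j}{\gamma_{n+j}}=\frac{b_nb_d}{b_N}.
$$
Let $\beta=p(p-1)/4\ge0$. By (\ref{vartheta}) and (\ref{power}), the conditional mean of $\theta_j^p$ is at most $1+\beta\big(\frac1j-\frac1{n+j}\big)+C_pj^{-3/2}$. The bound on $\EE Y_K^p$ follows, since
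\begin{equation}\label{harm}
\sum_{j=1}^d\Big(\frac1j-\frac1{n+j}\Big)=\log\frac{nd}N+O(1).
\end{equation}
Both bounds extend to all bodies by Fatou's lemma. If $\dim K=n$, then at each step $u$ is uniform on the unit sphere of the $j$-dimensional space orthogonal to $K_j$. Thus $\EE\theta_j^2=\gamma_j/\gamma_{n+j}$ given the past, and the first bound is attained.
\end{proof}

The next lemma will provide uniform integrability.

\begin{lemma}\label{lemui}
For every body $K$ one has $\EE Y_K^{11/5}\le Ce^{2\sigma^2}$.
\end{lemma}

\begin{proof}
Let $p=11/5$, so that $\beta=p(p-1)/4<2/3$. Fix $j\ge2$, condition on the past, and let $\delta=(m_{j-1}-m_j)/(1+m_j)$. Lemma \ref{lemmain} with $K'=K$ gives
$$
\|\delta\|_2\le C/j,\qquad\EE\delta=-m_j/j^2+O(j^{-4/3}).
$$
Since $1+\delta\ge1/(1+j)$, we have $(1+\delta)^{-\beta}\le1-\beta\delta+Cj^\beta\delta^2$. The moment bounds on $\theta_j-1$, together with $|\delta|\le j$, give
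$$
\EE[\theta_j^p\delta]=\EE\delta+O(j^{-3/2}),\qquad
\EE[\theta_j^p\delta^2]\le2^p\EE\delta^2+j^2\,\EE[\theta_j^p\mathbf 1_{\{\theta_j>2\}}]\le Cj^{-2}.
$$
When these are combined with (\ref{vartheta}) and (\ref{power}), the terms containing $m_j$ cancel, and
$$
\EE\Big[\theta_j^p\Big(\frac{1+m_j}{1+m_{j-1}}\Big)^\beta\Big]\le1+\beta\Big(\frac1j-\frac1{n+j}\Big)+Cj^{-4/3}.
$$
With $m_0=0$, this holds for $j=1$ as well. Iterating and using (\ref{harm}), we obtain $(1+m)^\beta\,\EE Y_K^p\le C(nd/N)^\beta$.
\end{proof}

\section{The approximating ellipsoid}

In this section we prove Theorems \ref{thmell} and \ref{thmconst}. We will show that two bodies with nearly the same matrix $\bP$ have nearly the same normalized projection volumes.

Project $K$ and $K'$ along the same random hyperplanes. Fix $\mu\in[0,n]$, define
$$
m_j^*=\frac{\mu j}{\mu+j},
$$
and let $e_j$ be the largest distance from $m_j^*$ to one of the numbers $m(K_j,K_j)$, $m(K_j',K_j')$ and $m(K_j,K_j')$.

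\begin{lemma}\label{lemtrack}
If $e_d\le1$ and $L\ge1+\mu$, then
$$
\PP\Big(\max_{1\le j\le d}e_j>L^{3/4}\Big)\le CL^{-1/2}.
$$
\end{lemma}

\begin{proof}
We may assume that $L$ is large. Stop the process when $e_j$ first exceeds $L^{3/4}$. Before that time, the number $M$ of Lemma \ref{lemmain} is at most $C\min(L,j)$. Also,
$$
m_{j-1}^*=m_j^*-(m_j^*/j)^2+O(m_j^*/j^2).
$$
Let $z_j$ be one of the three overlaps. By Lemma \ref{lemmain}, for $j\ge2$ before the stopping time,
$$
z_{j-1}-m_{j-1}^*=\Big(1-\frac{z_j+m_j^*}{j^2}\Big)(z_j-m_j^*)+\eta_j+\xi_j .
$$
Here $|\eta_j|\le C\min(L,j)j^{-4/3}$, and the $\xi_j$ are martingale differences with conditional variances at most $C\min(L,j)^2j^{-2}$. These two bounds sum to at most $CL^{2/3}$ and $CL$, respectively.

The coefficient in parentheses lies in $[0,1]$. Summation by parts therefore gives, up to and including the stopping time,
$$
|z_j-m_j^*|\le1+CL^{2/3}+2\max_{k\ge j}\Big|\sum_{i>k}\xi_i\Big| .
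$$
Doob's inequality for the stopped martingale finishes the proof.
\end{proof}

The last projections are controlled by the following estimate.

\begin{lemma}\label{lemlast}
For $0<\eta\le1/2$ one has $\PP(|Y_K-1|>\eta)\le C\eta^{-2}(1-m/d)$.
\end{lemma}

\begin{proof}
Note that $1-m/d=ds_d$. Let $\tau$ be the largest $j\ge1$ with $s_j>1/d$, and let $\tau=0$ if there is none. Since $\prod_{j\le d}(1+C/d+C/j^2)$ is bounded, Lemma \ref{lemsmall} gives
$$
\EE\big[Y_{j\vee\tau}^2\,s_{j\vee\tau}\big]\le Cs_d,\qquad\forall j\ge1 .
$$
As $v_j\le s_j$, summing over $j$ gives $\EE(Y_\tau-1)^2\le Cds_d$. The case $j=1$ gives $\PP(\tau\ge1,\ Y_\tau\ge1/2)\le Cds_d$. These two bounds imply the lemma.
\end{proof}

We also record an expansion of the logarithm. The martingale differences $(\theta_j-1)^2-v_j$ have variances $O(j^{-2})$. So by (\ref{log}), for all $0\le\ell\le d$,
\begin{equation}\label{expand}
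\EE\Big|\log Y_\ell-\sum_{j>\ell}(\theta_j-1)+\frac12\sum_{j>\ell}v_j\Big|\le\frac C{\sqrt{1+\ell}} .
\end{equation}
Since $(j-m_j^*)/j^2=1/(j+\mu)$, formula (\ref{vartheta}) reads
\begin{equation}\label{vj}
v_j=\frac12\Big(\frac1{j+\mu}-\frac1{j+n}\Big)+O\Big(\frac{1+e_j}{j^2}\Big).
\end{equation}

\begin{lemma}\label{lemcompare}
If $e_d\le1/N$, then $\Lambda=Y_K/Y_{K'}$ satisfies (\ref{tight}) and (\ref{close}).
\end{lemma}

\begin{proof}
Let $L\ge1+\mu$ be larger than a suitable universal constant, and set $\ell=\min(d,\lfloor L^{7/8}\rfloor)$. We first claim that
\begin{equation}\label{early}
\PP\big(|\log(Y_\ell/Y_\ell')|>CL^{-1/24}\big)\le CL^{-1/24}.
\end{equation}
This is trivial if $\ell=d$. Otherwise, stop the process as in Lemma \ref{lemtrack}. Before stopping,
$$
|\bQ_j-\bQ_j'|^2=2m(K_j,K_j')-m(K_j,K_j)-m(K_j',K_j')\le4L^{3/4}.
$$
By Lemma \ref{lemtheta}, the stopped martingale $\sum_{j>\ell}(\theta_j-\theta_j')$ has variance at most $CL^{3/4}/\ell\le CL^{-1/8}$. If the process is not stopped, then $\sum_{j>\ell}|v_j-v_j'|\le CL^{-1/8}$ by (\ref{vj}). Now (\ref{early}) follows from (\ref{expand}), Lemma \ref{lemtrack} and Markov's inequality.

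To prove (\ref{close}), we may assume that $\mu$ is large, and we take $L=1+\mu$. If the process is not stopped, then both $K_\ell$ and $K'_\ell$ satisfy
$$
1-\frac{m_\ell}\ell\le\frac\ell{\ell+\mu}+\frac{e_\ell}\ell\le CL^{-1/8}.
$$
When $\ell=d$, we have used $e_d\le1/N\le1/L$. Lemma \ref{lemlast}, applied conditionally to $K_\ell$, gives
\begin{equation}\label{late}
\PP\big(|Y_0/Y_\ell-1|>L^{-1/24}\big)\le CL^{-1/24},
\end{equation}
and the same holds for $K'$. Together with (\ref{early}), this proves (\ref{close}).

To prove (\ref{tight}), we may assume that $\lambda$ is large. If $\lambda<1+\mu$, it follows from (\ref{close}). Otherwise take $L=\lambda$. We have $\EE[Y_0/Y_\ell]=1$, and $\EE(Y_0/Y_\ell)^{-1/2}\le CL^{3/16}$ by Theorem \ref{thmmom}. Hence $Y_0/Y_\ell$ and $Y_0'/Y_\ell'$ both lie in $[L^{-1/2},L^{1/4}]$, except with probability $CL^{-1/16}$. We conclude by (\ref{early}).
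\end{proof}

\begin{proof}[Proof of Theorem \ref{thmell}]
Let $K$ be any body, and choose coordinates in which $\bP=\mathrm{diag}(p_1,\dots,p_N)$. For $y\in\RR^N$, let $\mathcal E_y$ be the ellipsoid with semi-axes $e^{y_i}$. Consider the smooth function
$$
\psi(y)=\sum_ip_iy_i-\log V_n(\mathcal E_y).
$$
Since $0\le p_i\le1$ and $\sum p_i=n$, we have $\sum p_iy_i\le\max_{|J|=n}\sum_{i\in J}y_i$. On the other hand, $V_n(\mathcal E_y)$ is at least the volume of any $n$-dimensional coordinate section of $\mathcal E_y$. Thus $\psi$ is bounded above, and so its gradient takes arbitrarily small values.

The matrix $\bP(\mathcal E_y)$ is diagonal by symmetry. By (\ref{grad}), $\nabla\psi(y)$ is the diagonal of $\bP-\bP(\mathcal E_y)$. So there are ellipsoids $\mathcal E$ with $\bP(\mathcal E)$ arbitrarily close to $\bP$. We rescale $\mathcal E$ so that $V_n(\mathcal E)=V_n(K)$.

With $\mu=\mu(K)$ we have $m_d^*=m$. We may therefore apply Lemma \ref{lemcompare} to $\mathcal E$ and to smooth bodies converging to $K$, and pass to the limit.
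\end{proof}

\begin{proof}[Proof of Theorem \ref{thmconst}]
If $K$ contains a ball, then $V_n(AK)$ is at least a fixed multiple of the product of the $n$ largest singular values of $A$. Hence $V_n(AK)$ attains a minimum on $SL(N)$. By (\ref{grad}), $\bP$ is scalar at the minimum.

If $\bP=\frac nNI$, then $\mu=n$ and $\sigma=0$, and we may take $\mathcal E$ to be a ball. Thus $\PP(|Y_K-1|>Cn^{-c})\le Cn^{-c}$. By Lemma \ref{lemui}, $\EE Y_K^{11/5}\le C$. H\"older's inequality now bounds the variance, with a smaller value of $c$.
\end{proof}

\section{The limiting distribution of the volume}

We use the martingale central limit theorem in the following form \cite[Corollary 3.1]{HH}. Suppose that the sums of the conditional variances in an array of martingale differences converge in probability to a constant $v$, and that the sums of their third absolute moments tend to zero. Then the row sums converge in law to $\mathcal N(0,v)$.

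\begin{proof}[Proof of Theorem \ref{thmclt}]
By approximating each body closely enough, we may assume that the bodies are smooth. We use the previous section with $K'=K$ and $\mu=\mu(K)$, so that $e_d=0$. Passing to subsequences, it is enough to consider two cases.

Suppose first that $\mu\to\infty$. Then $m\to\infty$, since $1/m=1/\mu+1/d$. Take $L=1+\mu$ and $\ell=\min(d,\lfloor L^{7/8}\rfloor)$, so that $\ell\to\infty$ and $\ell/\mu\to0$. By (\ref{vj}) and Lemma \ref{lemtrack},
$$
\sum_{j>\ell}v_j=\frac12\log\frac{(d+\mu)\,n}{\mu N}+o_{\PP}(1)=\sigma^2+o_{\PP}(1).
$$
By (\ref{late}) and (\ref{expand}),
$$
\log Y_K+\frac{\sigma^2}2=\sum_{j>\ell}(\theta_j-1)+o_{\PP}(1).
$$
Since $\sum_{j>\ell}\EE|\theta_j-1|^3\le C\ell^{-1/2}$, both limit laws follow from the martingale central limit theorem.

Suppose next that $\mu$ is bounded. Then $\sigma^2=\frac12\log(nd/N)+O(1)\to\infty$. By Lemma \ref{lemtrack}, $\max_je_j$ is bounded in probability. So (\ref{vj}) and (\ref{expand}), with $\ell=0$, give
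$$
\sum_jv_j=\sigma^2+O_{\PP}(1),\qquad\log Y_K+\frac{\sigma^2}2=\sum_j(\theta_j-1)+O_{\PP}(1).
$$
As $\sum_j\EE|\theta_j-1|^3\le C$, the same theorem applies after division by $\sigma$.

Finally, $Y_K^2$ is uniformly integrable when $\sigma$ is bounded, by Lemma \ref{lemui}. This gives the convergence of the variance in (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{corhull}]
Suppose first that the index set is finite. Then the convex hull is $GK$, where $K\subset\RR^N$ is a polytope and $G$ is a standard Gaussian $n\times N$ matrix. We are free to take $N$ as large as we wish. The row space $F$ of $G$ is uniform and independent of $GG^T$, and
$$
\Vol_n(GK)=\det(GG^T)^{1/2}\,\Vol_n(K|F).
$$
The first factor is a product of independent variables $\chi_{d+1},\dots,\chi_N$. Thus $H_n=DY_K$, where $D$ is independent of $Y_K$, $\EE D=1$ and $\EE D^2=b_N/b_d$. Theorem \ref{thmmom} gives $\EE H_n^2\le b_n$, with equality if $\dim K=n$.

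Differentiating the density of $Ge^{tA}$ at $t=0$ and using (\ref{grad}), we find that
$$
\bP=\EE\big[H_n(G^TG-nI)\big].
$$
The variable $H_n$ is invariant under permutations and sign changes of the rows $g_i$ of $G$. Its second chaos component is therefore $\frac1{2n}\sum_i(\ip{\bP g_i,g_i}-n)$. It follows that $q_n=\tr\,\bP^2/n\in[0,1]$ and $m=n(1-q_n)$.

For a countable index set, the volume is the increasing limit of the volumes associated with finite subsets. The convergence holds in $L^2$, because the supremum of a bounded Gaussian process has all moments. So the second moment bound and the value of $q_n$ pass to the limit.

For each $n$, choose a finite subset so large that $H_n$ changes by $o(1)$ in $L^2$, $\log H_n$ changes by $o_{\PP}(1)$, and $nq_n$ changes by $o(1)$. Then choose $N\ge n^3$. Now $D\to1$ in $L^2$ and $nd/N=n+o(1)$, so Theorem \ref{thmclt} gives the stated limit laws. The criterion for concentration follows by passing to subsequences along which $q_n$ converges.
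\end{proof}

\section{Comments and open questions}

\subsection{The rate of convergence}
Our proof gives a small exponent $c$ in Theorem \ref{thmconst}, and we have not tried to optimize it. The volume of the projection of the unit cube along a unit vector $x$ is $\sum|x_i|$, whose relative variance is of order $1/N$. Hence $c$ cannot exceed $1$.

\begin{question}
Does $\bP=\frac nNI$ imply that $\Var\,Y_K\le C/n$?
\end{question}

\subsection{Other moments}
Theorem \ref{thmmom} identifies extremal bodies for the second moment only. For $n=1$, segments are extremal for all positive moments \cite{LO}.

\begin{question}
Is $\EE Y_K^p$ maximized by $n$-dimensional bodies for every $n$ and every $p\ge1$?
\end{question}

\subsection{Surface area and other intrinsic volumes}
The variable $Y_j$ is the normalized $n$-th intrinsic volume of an $(n+j)$-dimensional projection. For $j=1$ it is the normalized surface area. Since $Y_j$ is a conditional expectation of $Y_K$, Theorem \ref{thmconst} and the upper bounds of Theorem \ref{thmmom} hold for all of these quantities.

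\end{document}
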